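\documentclass{amsart}
\usepackage{amssymb}

\title[Non-commutative groups acting on affine three-space]{The Linearization Problem for Non-commutative Groups in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\name}[1]{\textsc{#1\/}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Cst}{{\mathbb C}^{*}}
\renewcommand{\AA}{{\mathbb A}}
\newcommand{\OOO}{\mathcal O}
\newcommand{\RRR}{\mathcal R}
\newcommand{\pp}{\mathfrak p}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
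\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{abstract}
\name{Kraft} and \name{Russell} proved that faithful actions of infinite reductive groups on complex affine $3$-space are linearizable. We extend this to all non-commutative reductive groups for which it is true. Such a group $G$ has a faithful non-linearizable action on $\AA^{3}$ if and only if $G$ is finite and has a cyclic normal subgroup with cyclic quotient whose centralizer has index two. Each of these groups has uncountably many non-linearizable actions. They are also exactly the groups for which the conjecture of \name{Kraft} and \name{Russell} on actions normalizing a variable fails.
\end{abstract}

\maketitle

\section{Introduction and main results}
\subsection{Linearization}
We work over $\CC$ and put $X:=\AA^{3}$ and $R:=\OOO(X)$. An action of a reductive group $G$ on $X$ is {\it linearizable\/} if $R$ is generated by a $G$-stable subspace of dimension three. \name{Kraft} and \name{Russell} showed that this holds whenever $G$ is infinite and acts faithfully \cite[Theorem~1]{KR14}. They left the case of finite groups open.

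Finite groups of tame automorphisms of $\AA^{3}$ are linearizable \cite{LP21}. On $\AA^{4}$ there are non-linearizable actions of dihedral groups \cite{MMP91}, including $S_{3}$ \cite{FM02}. The recent counterexample to cancellation (\cite{Ope26}, see also \cite{ADWW26}) gives non-linearizable actions of cyclic groups on $\AA^{5}$. None of these constructions applies in dimension three. There the answer depends on the following class of groups.

\begin{defn}
A finite group $G$ is {\it exceptional\/} if it has a cyclic normal subgroup $H$ such that $G/H$ is cyclic and the centralizer of $H$ has index two.
\end{defn}

\begin{thm}\label{main.thm}
Let $G$ be a non-commutative reductive group.
\be
\item[(a)] If $G$ is not exceptional, then every faithful action of $G$ on $\AA^{3}$ is linearizable.
\item[(b)] If $G$ is exceptional, then it has uncountably many pairwise non-isomorphic faithful actions on $\AA^{3}$ which are not linearizable.
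\ee
\end{thm}

For example, the dihedral and the quaternion group of order $8$ are exceptional, but their products with $\ZZ/2$ are not. No group of odd order is exceptional. Theorem~\ref{main.thm} says nothing about finite commutative groups, and we do not solve the linearization problem for them.

\subsection{Actions normalizing a variable}
An action which fixes a variable of $R$ is linearizable \cite[Corollary~1]{KR14}; see \cite{KKP20} for a holomorphic version. \name{Kraft} and \name{Russell} conjectured that it suffices to {\it normalize\/} a variable $z$, i.e. to stabilize $\CC z$. We settle this for all groups, commutative or not.

\begin{thm}\label{variable.thm}
A reductive group has a faithful non-linearizable action on $\AA^{3}$ which normalizes a variable if and only if it is exceptional.
\end{thm}

\subsection{Fibrations and cones}
The non-linearizable actions are obtained in section~\ref{examples.sec} by regluing fibers of a linear action. For the converse we run an equivariant minimal model program (section~\ref{mmp.sec}). It produces a $G$-stable fibration by lines, a $G$-stable fibration by ruled surfaces, or a degeneration of $X$ to a cone. These cases are treated in sections~\ref{lines.sec}--\ref{cones.sec}. The main point in the last case is that $G$ cannot permute the singular curves of the cone. This comes from theorems of \name{Stallings} and \name{Braun} on fundamental groups.

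Several ideas are borrowed. Leading parts of derivations are used as by \name{Kaliman} and \name{Makar-Limanov} \cite{KML97}. The topology of the quotient map in section~\ref{lines.sec} follows \name{Kaliman} \cite{Kal04}. The log minimal model program was applied to affine threefolds by \name{Kishimoto} \cite{Kis06}. Cones with an isolated singularity arising from completions of $\CC^{n}$ were studied, with other methods, by \name{Li} and \name{Zhou} \cite{LZ24}.

\bigskip
\section{Preliminaries}
In view of \cite[Theorem~1]{KR14}, from now on $G$ is finite and acts faithfully.

\begin{lem}\label{groups.lem}
A non-commutative group $G$ is exceptional in the following cases.
\be
\item[(a)] $G\subset\GL_{2}\times\Cst$, and $H:=G\cap\GL_{2}$ is cyclic, or dihedral of order $2n$ with $n$ odd.
\item[(b)] $G$ is a central extension of $S_{3}$ by a cyclic group $Z$.
\ee
\end{lem}
\begin{proof}
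For odd $n\geq3$ the product of the dihedral group of order $2n$ with $\ZZ/m$ is exceptional: use the product of the rotations with the $2$-part of $\ZZ/m$.

(a) Since $G/H$ is cyclic, $H$ is not central. If $H$ is cyclic, it has two eigenlines with distinct characters. They are permuted by $G$, and their stabilizer is the centralizer of $H$. If $H$ is dihedral, every automorphism of $H$ preserving the character of $\CC^{2}$ is inner. Hence $G\simeq H\times G/H$.

(b) The preimage of $A_{3}$ is commutative, so $[G,G]$ has order $3$ and maps onto $A_{3}$. The group $G/[G,G]$ contains $Z$ with index two. If it is cyclic, take $H=[G,G]$. Otherwise it is $Z\times\ZZ/2$, and $G\simeq S_{3}\times Z$.
\end{proof}

\begin{lem}\label{lattice.lem}
Let $G$ act on $\CC[p]$ with $p$ semi-invariant, and put $K:=\CC(p)$.
\be
\item[(a)] A free $\CC[p]$-module $M$ of finite rank with a semilinear action has the form $\CC[p]\otimes W$ for a representation $W$. Consequently, a finite dimensional $K$-space with a semilinear action has the form $K\otimes W$.
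\item[(b)] If $W$ is irreducible, then $K\otimes W$ has no proper non-zero $G$-stable $K$-subspace.
\ee
\end{lem}
\begin{proof}
(a) A basis of a $G$-stable complement of $pM$ is a basis of $K\otimes M$. Let $M_{n}\subset M$ consist of the elements whose coordinates have degree $\leq n$. These spaces are $G$-stable and vanish for $n\ll0$. Choose $G$-stable complements $W_{n}$ of $M_{n-1}+pM_{n-1}$ in $M_{n}$. They generate $M$. Multiplication by $p$ embeds $M_{n-1}/M_{n-2}$ into $M_{n}/M_{n-1}$, whose dimension is at most the rank. So $\sum\dim W_{n}$ is at most the rank.

(b) Intersect the subspace with $\CC[p]\otimes W$ and reduce modulo $p$.
\end{proof}

We use two facts from \name{Smith} theory \cite[Chap.~III]{Bre72}, for a prime $\ell$ and an $\ell$-group $P$. First, the smooth variety $X^{P}$ is $\FF_{\ell}$-acyclic. So it is non-empty and connected, and it is an affine line if it is a curve. Second, $\dim H_{*}(M^{P},\FF_{\ell})\leq\dim H_{*}(M,\FF_{\ell})$ for a finite $P$-complex $M$. An element of $G$ is a {\it reflection\/} if its fixed locus is a surface.

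A non-zero derivation $\partial$ of a filtered domain has a non-zero homogeneous {\it leading part\/} $\bar\partial$, provided that the graded domain is finitely generated or the filtration comes from a monomial valuation. If $\partial$ is locally nilpotent, then so is $\bar\partial$. It kills the leading forms of the elements of $\ker\partial$ (see \cite{KML97}).

\bigskip
\section{Non-linearizable actions}\label{examples.sec}
Let $G$ be exceptional and let $H$ be as in the definition. The centralizer $G_{0}$ of $H$ is commutative. Fix $\sigma\in G\setminus G_{0}$, a character $\chi$ of $G$ with kernel $H$, and a character $\psi$ of $G_{0}$ which is faithful on $H$. Let $2m$ be the order of $\chi$.

Let $G$ act linearly on $R_{0}:=\CC[x,y,z]$, by $\chi$ on $z$ and by the representation induced from $\psi$ on $\CC x\oplus\CC y$, where $y=\sigma x$. The characters of $H$ on $x$ and $y$ are distinct, so this representation is irreducible. Choose $r\geq2$ such that $y$ and $x^{r}$ have the same $H$-character. Then choose $k\geq0$ such that $y$ and $z^{k}x^{r}$ have the same $G_{0}$-character. The derivations
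$$
\xi:=z^{k}x^{r}\partial_{y},\qquad \xi':=\sigma\xi\sigma^{-1}
$$
commute with $G_{0}$ and are exchanged by $\sigma$. Let $h\in\CC[z^{m}]$ be non-constant and coprime to $h':=\sigma h$, for example $h=z^{m}-1$. Inside $K[x,y]$, where $K:=\CC(z)$, put
$$
A_{1}:=\exp(\xi/h^{2})\bigl(R_{0}[1/h']\bigr),\quad A_{2}:=\exp(\xi'/h'^{2})\bigl(R_{0}[1/h]\bigr),\quad A:=A_{1}\cap A_{2}.
$$
The group $G$ permutes $A_{1}$ and $A_{2}$, hence acts faithfully on $A$.

\begin{lem}\label{poly.lem}
$A$ is a polynomial ring in three variables, one of which is $z$.
\end{lem}
\begin{proof}
Since $A_{2}[1/h']=R_{0}[1/hh']$, the derivation $h'^{N}\xi$ preserves $A_{2}$ for large $N$. Choose $b\in\CC[z]$ with $b\equiv1\bmod h^{2}$ and $b\equiv0\bmod h'^{N}$, and put
$$
\beta:=\exp(b\xi/h^{2})\circ\exp(\xi'/h'^{2}).
$$
The first congruence gives $\beta(R_{0}[1/h'])=A_{1}$, and the second gives $\beta(R_{0}[1/h])=A_{2}$. Hence $\beta(R_{0})=A$.
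\end{proof}

We filter $A$ by the total degree in $x,y$, so that $\gr A\subset K[x,y]$.

\begin{lem}\label{direction.lem}
The algebra $\gr A$ is finitely generated, and its singular locus is the zero set of $hh'$. For every locally nilpotent derivation $\partial\neq0$ of $A$ there is a linear form $l\in Kx+Ky$ such that the leading form of each $f\in\ker\partial$ lies in $K\,l^{\deg f}$.
\end{lem}
\begin{proof}
Put $O:=\CC[z,1/zh']$ and $\pi:=h^{2}/z^{k}$. Note that $h(0)\neq0$. Then $O\otimes_{\CC[z]}A$ is generated over $O$ by $x$, $u:=\pi y$ and $v:=y+x^{r}/\pi$, and $x^{r}=\pi v-u$. It is thus spanned by the $x^{i}u^{j}v^{n}$ with $i<r$, whose leading forms are linearly independent over $K$. Therefore
$$
O\otimes_{\CC[z]}\gr A\simeq O[x,u,v]/(\pi v-x^{r}).
$$
The singular locus of this hypersurface is $\{h=0\}$. The same computation applies near the zeros of $h'$, and $(\gr A)[1/hh']=R_{0}[1/hh']$. This proves the first claim.

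The $\CC^{+}$-action defined by $\bar\partial$ preserves the smooth locus, on which $hh'$ is a unit. Hence $\bar\partial z=0$, and $\bar\partial$ is a non-zero locally nilpotent $K$-derivation of $K[x,y]$. Its kernel is factorially closed, also over $\bar K$. So all linear factors of all forms in the kernel are proportional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.thm}(b)]
Suppose that $A$ is generated by a $G$-stable space $W$ of dimension three. Any two elements of $W$ are killed by a common partial derivative. By Lemma~\ref{direction.lem} the elements of $W$ of positive degree all define the same line $Kl$. This line is $G$-stable, contradicting Lemma~\ref{lattice.lem}(b).

For the same reason, a semi-invariant killed by a non-zero locally nilpotent derivation lies in $\CC[z]$. So a $G$-isomorphism $\phi$ between two of our algebras sends $z$ to a multiple $\lambda z$, and extends to $K[x,y]$. The leading form of the variable $\phi(x)$ is, up to a factor in $K$, a power of a linear form. As $\phi(x)$ is an eigenvector of $H$, this form is $x$ or $y$, and $\phi(y)=\sigma\phi(x)$ gives the other one. The Jacobian of $\phi(x),\phi(y)$ lies in $K^{*}$, so both have degree one. Thus $\phi$ preserves the filtration. By Lemma~\ref{direction.lem} the set of zeros of $hh'$, up to scaling, is an invariant of the action. It takes uncountably many values.
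\end{proof}

\bigskip
\section{Equivariant completions}\label{mmp.sec}
Let either $k=\CC$ and $U=X$, or $k=\CC(p)$ and $U$ the generic fiber of a semi-invariant $p\in R$ with irreducible general fibers. Then $U$ is smooth, affine and factorial. We write $\bar\kappa$ for the logarithmic Kodaira dimension.

\begin{defn}
A {\it Fano completion\/} of $U$ is an equivariant projective completion $V$ over $k$ such that $B:=V\setminus U$ is a geometrically irreducible ample divisor, $(V,B)$ is plt, and $K_{V}+B\sim-aB$ with $a>0$.
\end{defn}

Such a completion defines a $G$-invariant degree $\deg:=-\ord_{B}$ on $\OOO(U)$. Put $\RRR:=\bigoplus_{n\geq0}H^{0}(V,nB)$, and let $s$ be the element $1$ in degree one. Then $\RRR[1/s]=\OOO(U)[s^{\pm1}]$ and $\RRR/s\RRR=\gr\OOO(U)$, so $\RRR$ is factorial. We call $Y:=\Spec\gr\OOO(U)$ the {\it cone}. The pair $(\Spec\RRR,Y)$ is plt, being a cone over a plt log Fano pair (see \cite{Kol04}, \cite[\S3.1]{Kol13}). Hence $Y$ is normal, Gorenstein and canonical. Its canonical module is generated in degree $a$.

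\begin{lem}\label{mmp.lem}
Assume that $\OOO(U)^{*}=k^{*}$ and $\bar\kappa(U)=-\infty$. Then $U$ has a Fano completion, or a $G$-stable open subset of $U$ has an equivariant dominant morphism to a variety $Z$, with $0<\dim Z<\dim U$, whose general fibers have $\bar\kappa=-\infty$.
\end{lem}
\begin{proof}
Choose an equivariant smooth completion whose boundary has simple normal crossings and is the support of an effective invariant ample divisor $D$. Since $\dim U\leq3$, the log canonical divisor is not pseudo-effective. So the equivariant minimal model program with scaling of $D$ ends with a $G\QQ$-factorial dlt pair $(V,B)$ and a Mori fibration $V\to Z$ (see \cite{BCHM10}, \cite{Pro21}). At each step $D$ is positive on the contracted curves and negative on the flipped ones. Therefore $V\setminus B$ is an open subset of $U$. If $\dim Z>0$ we are done. So let $V$ have invariant Picard number one. Then $B$ and $-(K_{V}+B)$ are ample.

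(a) Assume that $V\setminus B\neq U$. The complement is a $G$-stable divisor $\{h=0\}$. Replacing $h$ by a power, its divisors of zeros and poles on $V$ are Cartier; they are supported on $B$. Let $V_{1}$ be the normalized graph of $h\colon V\dashrightarrow\PP^{1}$. An exceptional divisor of $V_{1}\to V$ dominates a component of the intersection of two components of $B$. There the pair has generically normal crossings and the divisor is toric, so its log discrepancy is zero. Hence the log canonical divisor of a general fiber of $V_{1}\to\PP^{1}$ is the pull-back of $K_{V}+B$, and $h$ is the required morphism.

(b) Assume that $V\setminus B=U$ and that $B$ is geometrically reducible. The $k$-components of $B$ form a basis of $\Cl(V)$, hence a single $G$-orbit. Being log Fano, $(V,B)$ has a unique minimal log canonical center. Let $V'\to V$ extract the divisor $B_{0}$ given by blowing up its generic point, and let $B'$ be the reduced boundary. Then $(V',B')$ is dlt and crepant over $(V,B)$, of invariant Picard number two.

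Run the program for $(V',B')$ with scaling of the pull-back of $B$. After some flips we reach a fibration with base of positive dimension, or a divisorial contraction to a log Fano pair. The contracted divisor is not $B_{0}$, for then the new pair would be $(V,B)$ and $B_{0}$ would have positive log discrepancy. If the contracted divisor meets $U$, we are in case (a). Otherwise it is the transform of $B$, and the new boundary is $B_{0}$, which is geometrically irreducible. Then we have a Fano completion or are in case (a).
\end{proof}

\begin{prop}\label{cases.prop}
One of the following holds.
\be
\item[(A)] $G$ stabilizes the kernel of a non-zero locally nilpotent derivation of $R$.
\item[(B)] There is a semi-invariant $p\in R$ such that all $p-c$, $c\in\CC$, are prime and the generic fiber of $p$ has a Fano completion.
\item[(C)] $X$ has a Fano completion, and no non-constant semi-invariant has degree less than $a$.
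\ee
\end{prop}
\begin{proof}
Suppose that an equivariant rational map from $X$ to a surface has unions of affine lines as general fibers. It gives a cylinder in $X$, which is a principal open set since $R$ is factorial. So (A) holds. Recall also that a smooth affine surface with $\bar\kappa=-\infty$ contains a cylinder (\name{Miyanishi-Sugie}, \name{Fujita}; see \cite{Miy01}).

Next suppose that the general fibers of some non-constant semi-invariant have $\bar\kappa=-\infty$. By Stein factorization we get such a semi-invariant $p$ with irreducible general fibers. The units of the generic fiber are constant along the lines in the fibers of $p$. If they are not all in $\CC(p)$, they define a map to a surface as above. Otherwise all $p-c$ are prime, and Lemma~\ref{mmp.lem} over $\CC(p)$ gives (A) or (B).

Now apply Lemma~\ref{mmp.lem} to $X$. If $\dim Z=2$ we have (A). If $\dim Z=1$, the map is $f/g$ with coprime $f,g\in R$ spanning a $G$-stable space. The general surface $\{f=\lambda g,\ g\neq0\}$ contains a cylinder, and $f,g$ are constant on its lines. If $f,g$ are algebraically independent we get (A). Otherwise they are polynomials in a semi-invariant $p$, and the previous paragraph applies.

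Finally, let $V$ be a Fano completion and $h$ a non-constant semi-invariant with $\deg h<a$. Let $F$ be the closure of a general fiber of $h$. Then $K_{V}+B+F\sim-(a-\deg h)B$. By inversion of adjunction, the different on the normalization of $F$ contains each curve over $B$ with coefficient $\geq1$. Hence $\bar\kappa(F\cap X)=-\infty$, and (A) or (B) holds.
\end{proof}

{\it In sections~\ref{lines.sec}--\ref{cones.sec} the group $G$ is non-commutative and not exceptional.}

\bigskip
\section{Fibrations by lines}\label{lines.sec}

\begin{prop}\label{A.prop}
In case (A) the action is linearizable.
\end{prop}

Let $D$ be an irreducible locally nilpotent derivation with $G$-stable kernel $A$. It is unique up to a scalar. We have $A=\CC[f,g]$ by \cite{Miy85}, and we can assume that $W:=\CC f\oplus\CC g$ is $G$-stable, since finite group actions on the plane are linearizable. The ideal $A\cap D(R)$ is principal \cite{DK09}, say generated by $\pi=DT$. By averaging we can take $T$ semi-invariant.

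Since $R[1/\pi]=A[1/\pi][T]$, the group acts faithfully on $W\oplus\CC T$, and so $W$ is irreducible. If $\pi$ is constant we are done. We assume that it is not and derive a contradiction.

Let $q\colon X\to\AA^{2}=\Spec A$ be the quotient map, $C:=\{\pi=0\}\subset\AA^{2}$ and $S:=q^{-1}(C)$. The prime factors $\pi_{i}$ of $\pi$ remain prime in $R$. They define components $C_{i}$ and $S_{i}$. The derivation $D$ is non-zero on $S_{i}$, so $S_{i}$ is generically an $\AA^{1}$-bundle over a curve $\Gamma_{i}$. Let $d_{i}$ be the degree of $\Gamma_{i}\to C_{i}$. Put $t:=T/\pi$. An element $h\in R$ of degree $n$ in $t$ has leading coefficient $D^{n}h/n!\in A$.

\begin{lem}\label{weights.lem}
We have $d_{i}\geq2$, and there are numbers $\phi_{i}\geq1/2$, constant on $G$-orbits, with the following properties.
\be
\item[(a)] The leading coefficient of an element of $R$ of degree $n$ in $t$ vanishes to order $\geq n\phi_{i}$ along $C_{i}$.
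\item[(b)] If $\phi_{i}<1$, then $\pi_{i}^{2}\nmid\pi$, and $T$ generates $\CC(\Gamma_{i})$ over $\CC(C_{i})$.
\ee
\end{lem}
\begin{proof}
Write $d=d_{i}$. Complete $A$ at $\pi_{i}$ and make a large finite Galois extension of the residue field, obtaining $O=\kappa[[\pi_{i}]]$. The closed fiber of $X_{O}$ has $d$ reduced components, permuted transitively by the Galois group. Choose a section through a general point of the $j$th one, and let $t_{j}$ be the polar part of the value of $t$ on it. The orbit map of this section shows that the valuation of the component is the Gauss valuation with respect to $t-t_{j}$. So the $t_{j}$ are distinct and conjugate. Put
$$
\phi_{i}:=-\frac1d\sum_{j\neq1}\ord(t_{1}-t_{j})\geq1-\frac1d.
$$
If $c\prod_{\rho}(t-\rho)\in R$, then $\ord c+\sum_{\rho}\min(0,\ord(\rho-t_{j}))\geq0$ for all $j$. If $t_{j_{0}}$ is closest to $\rho$, then $\ord(\rho-t_{j})\leq\ord(t_{j_{0}}-t_{j})$. Summing over $j$ gives (a).

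Let $t_{0}\in\CC(f,g)$ have the mean of the $t_{j}$ as its polar part. If $d=1$, then $t-t_{0}$ is regular along $S_{i}$, contradicting $\pi_{i}\mid\pi$. If $\phi_{i}<1$, all differences of the $t_{j}$ have simple poles. Then $\pi_{i}(t-t_{0})$ is regular along $S_{i}$ and takes distinct values on the $d$ components. This gives (b).
\end{proof}

\begin{lem}\label{degree.lem}
$\sum_{i}\phi_{i}\deg\pi_{i}<2$.
\end{lem}
\begin{proof}
Filter $R$ first by the degree in $t$ and then by the degree of the leading coefficient. The bigraded ring $\gr R\subset\CC[f,g,t]$ contains $f$ and $g$. Let $\partial$ be a locally nilpotent derivation of $R$ with $\partial(A)\neq0$, and let $\delta$ be its leading part. If $\delta$ killed $f$ and $g$, it would lower the degree in $t$, and then $\partial(A)=0$. Hence $\ker\delta$ contains an element $Q(f,g)t^{n}$ with $n>0$ and $Q$ a form. By Lemma~\ref{weights.lem}(a) we are done if $\deg Q<2n$. So assume that $\deg Q\geq2n$.

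Embed $\gr R$ into $F[\tau]$, where $F$ is an algebraic closure of the fraction field of $\ker\delta$ and $\delta=d/d\tau$. Since $q$ is smooth in codimension one, $\omega:=df\wedge dg\wedge dt$ is a volume form on $X$. So $\partial$ and $\delta$ preserve $\omega$. Put $e_{1}:=f\partial_{f}+g\partial_{g}$ and $e_{2}:=t\partial_{t}$. As $[e_{i},\delta]\in\CC\delta$, the contractions $\omega(\delta,e_{2},\cdot)$ and $\omega(\delta,e_{2},e_{1})$ are $\delta$-invariant.

If $g/f\in F$, the first contraction gives $tff'\in F^{*}$. Then $f^{\deg Q}$ and $(ff')^{n}$ are proportional, which contradicts $\deg Q\geq2n$.

So $g/f\notin F$, and the second contraction gives $t(fg'-f'g)\in F^{*}$. Hence $Q(f,g)$ and $(fg'-f'g)^{n}$ are proportional. Divide $f,g$ by their greatest common divisor in $F[\tau]$ to get $f_{1},g_{1}$. Since $\deg Q\geq2n$, we find that $Q(f_{1},g_{1})$ divides $w^{n}$, where $w:=f_{1}g_{1}'-f_{1}'g_{1}$.

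Let $\bar\pi_{i}$ be the leading form of $\pi_{i}$, and write formally $\prod\bar\pi_{i}^{\phi_{i}}=\prod l_{j}^{\theta_{j}}$ with non-proportional linear forms $l_{j}$. The polynomials $l_{j}(f_{1},g_{1})$ have a common degree $m\geq1$, except that one of them, say the first, has degree $m_{1}\leq m$. At a zero of order $\mu$ of one of them, $w$ has order $\mu-1$. Hence $\theta_{j}<1$ for $j\neq1$. Also $\theta_{1}<1$, because $G$ moves $\CC l_{1}$. Finally $\deg w<m+m_{1}$, and so
$$
m\sum\theta_{j}\leq\deg w+\theta_{1}(m-m_{1})<2m.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{A.prop}]
(a) Both $X$ and $\AA^{2}$ are acyclic, and $X\setminus S\simeq(\AA^{2}\setminus C)\times\AA^{1}$. By duality, the pull-back $H_{1}^{\BM}(C,\ZZ)\to H_{3}^{\BM}(S,\ZZ)$ of Borel-Moore homology is bijective.

Let $\bar\Gamma\to\bar C$ be the map of smooth complete models of $\bigsqcup\Gamma_{i}\to\bigsqcup C_{i}$. We consider $1$-chains $\gamma$ on $\bar\Gamma$ which, apart from their end points, avoid all special points. Their boundaries are divisors. The bijection above implies:
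\begin{quote}
$(*)$ If the closure of the preimage of $\gamma$ in $S$ is a Borel-Moore cycle, then $\partial\gamma$ is the pull-back of a divisor on $\bar C$ which has degree zero over each point of $C$.
\end{quote}
A path joining two points of $\bar\Gamma_{i}$ at infinity would contradict $(*)$, since $d_{i}\geq2$. So $\bar\Gamma_{i}$ and $\bar C_{i}$ have a single point at infinity. By Lemma~\ref{degree.lem} the curve $C$ has degree $\leq3$, and $G$ has no fixed point on the line at infinity. Hence $C$ is a single orbit of two or three lines with distinct directions, and $\phi_{i}<1$.

(b) Suppose that there are three lines. The image of $G$ in $\mathrm{PGL}(W)$ is then $S_{3}$, and the kernel $Z$ is central. An element of $Z$ acting trivially on $\Gamma_{1}$ fixes $f$, $g$ and, by Lemma~\ref{weights.lem}(b), also $T$. So $Z$ acts faithfully on $\bar\Gamma_{1}$, fixing the point at infinity. Thus $Z$ is cyclic and $G$ is exceptional by Lemma~\ref{groups.lem}(b), a contradiction.

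(c) So we can assume that $\pi=fg$, with $C_{1}=\{g=0\}$ and $d_{1}=d_{2}=d$. Choose a path in each $C_{i}$ from the origin to infinity. For $\lambda\in\PP^{1}$ let $\gamma_{i,\lambda}$ be the sum of those lifts to $\bar\Gamma_{i}$ which start at a point where $T=\lambda$. The closure of its preimage meets $q^{-1}(0)$ only where $T=\lambda$. The sum over $\lambda$ of the chains $\gamma_{1,\lambda}-\gamma_{2,\lambda}$ comes from a cycle on $C$. So each of them satisfies the hypothesis of $(*)$, and so does each $\gamma_{i,\infty}$. It follows that $T$ takes one and the same finite value at all points of $\bar\Gamma$ over the origin. We can assume that it is $0$.

The minimal equations $P_{1}(f,T)$ of $\Gamma_{1}$ and $P_{2}(g,T)$ of $\Gamma_{2}$ can therefore be scaled so that $P_{i}(0,T)=T^{d}$. Then $\Phi:=P_{1}+P_{2}-T^{d}$ equals $fgz$ for some $z\in R$, and $Dz=\partial\Phi/\partial T$ is non-zero on both $S_{i}$. Hence the map
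$$
\CC[f,g,T,z]/(fgz-\Phi)\to R
$$
is injective modulo $f$ and modulo $g$. It is bijective after inverting $fg$, so it is bijective. As $X$ is smooth, $\Phi$ has a non-zero linear part, which lies in $W$ because $d\geq2$. The ideal $(fg,\Phi)=fgR\cap A[T]$ is $G$-stable. So this linear part spans a $G$-stable line in $W$, a contradiction.
\end{proof}

\bigskip
\section{Fibrations by surfaces}\label{surfaces.sec}
We begin with a local result which serves in both remaining cases. Let $\pp$ be a $G$-stable point of the cone $Y$ at which $Y$ has a Du Val singularity. In case (B) this will be the vertex, and in case (C) the generic point of a singular curve. The residue field is $K=\CC(w)$ with $w$ semi-invariant. By Lemma~\ref{lattice.lem} and complete reducibility, the completion of $\RRR$ at $\pp$ has the form
$$
K[[x,y,t,s]]/(F),
$$
where $x,y,t$ span a representation $W_{3}$ of $G$ over $\CC$ and $F$ is semi-invariant.

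\begin{lem}\label{duval.lem}
Either
\be
\item[(i)] $W_{3}$ is irreducible, the singularity has type $A_{1}$, and $[G,G]$ contains a four-group $E$ acting on $W_{3}$ by the diagonal sign changes of determinant one,
\ee
or, in a suitable basis, $W':=\CC x\oplus\CC y$ is irreducible and $t$ is semi-invariant. In the second case $L:=X^{[G,G]}$ is an affine line, the closure of $L\times\Cst$ in $\Spec\RRR$ is defined at $\pp$ by $x=y=0$, and one of the following holds.
\be
\item[(ii)] $F$ contains $x^{2}$ and $y^{2}$, and $G$ contains reflections $\rho_{1},\rho_{2}$ which change the sign of $x$, resp. $y$, and fix $K$ and the other coordinates.
\item[(iii)] $F$ contains $t^{2}$ and a non-zero cubic form in $x,y$, and $G$ contains a central reflection $\rho$ of order $3$ acting non-trivially on $L$.
\ee
\end{lem}
\begin{proof}
The group $[G,G]$ fixes $K$ and $F$, and it embeds into $\SL(W_{3})$. Let $W_{3}$ be irreducible. By Lemma~\ref{lattice.lem}(b) the quadratic part of $F|_{s=0}$ is non-degenerate, so $[G,G]\subset\SO_{3}(\bar K)$. If $[G,G]$ contained no four-group, it would have a non-trivial characteristic cyclic subgroup, whose axis would be $G$-stable. This gives (i).

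Otherwise $W_{3}=W'\oplus\CC t$ with $W'$ irreducible, because $G$ is not commutative. Then $[G,G]\subset\SL(W')$, so $F$ has no terms of degree one in $x,y$. As the singularity is isolated, $F(0,0,t,0)$ is non-zero, of order $\geq2$. The fixed scheme of an element of $[G,G]$ of prime order is $\{x=y=0\}$, and $s$ is not a zero divisor on it. So the fixed locus of this element in $X$ is a curve, hence a line $L$, and $L=X^{[G,G]}$.

The group $G$ acts on $L$ through a cyclic quotient $G/H$, with a fixed point. The tangent representation there embeds $G$ into $\GL_{2}\times\Cst$ with $H=G\cap\GL_{2}$. Since $H$ acts trivially on $\{x=y=0\}$, it fixes $K$, $t$, and hence $F$. Let $b$ be the lowest homogeneous part of $F(x,y,0,0)$. It has degree $2$ or $3$ because the singularity is Du Val. Its roots are distinct by Lemma~\ref{lattice.lem}(b), and it is fixed by $H$.

If $\deg b=2$, then $H\subset\mathrm{O}_{2}(\bar K)$. By Lemma~\ref{groups.lem}(a), $H$ is dihedral of order divisible by $4$. This gives (ii).

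If $\deg b=3$, then $F$ contains $t^{2}$. The stabilizer of $b$ in $\SL_{2}$ has order $3$, and hence so has $[G,G]$. Therefore the image of $G$ in $\mathrm{PGL}(W')$ is $S_{3}$. The kernel $Z$ is central, and it is not cyclic by Lemma~\ref{groups.lem}(b). Now $Z\cap H$ has order dividing $3$ and $Z/(Z\cap H)$ is cyclic, so $Z\supset(\ZZ/3)^{2}$. This group maps to scalars in $\GL_{2}$, hence contains an element $\rho\neq1$ of the factor $\Cst$. This gives (iii).
\end{proof}

For the rest of this section we are in case (B). Put $K:=\CC(p)$ and $X_{c}:=\{p=c\}$.

\begin{lem}\label{curve.lem}
If $X_{c}$ dominates an affine curve $C$, then the normalization of $C$ is $\AA^{1}$. In particular, a finite group acting faithfully on $C$ is cyclic.
\end{lem}
\begin{proof}
We use rational coefficients. A general fiber is the complement of an ample curve $\PP^{1}$ in a rational surface with quotient singularities. So its $H^{1}$ vanishes and its $H^{2}$ is pure of weight two. Remove from $X$ finitely many fibers, including $X_{c}$, so that the rest $X'$ is a topological fiber bundle. Then $H^{2}(X')$ embeds into the $H^{2}$ of a fiber. It is thus pure of weight two, and so it is the image of $H^{2}(X)=0$ \cite[3.2.17]{Del71}. By duality $H_{3}^{\BM}(X_{c})=0$.

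If the normalization of $C$ were not $\AA^{1}$, it would carry a non-trivial Borel-Moore $1$-cycle avoiding any given finite set. Its preimage in $X_{c}$ would be a $3$-cycle. This cycle is non-trivial, because a dominant morphism of smooth varieties is injective on $H^{1}$.
\end{proof}

\begin{prop}\label{B.prop}
In case (B) the action is linearizable.
\end{prop}
\begin{proof}
The cone $Y$ is a surface over $K$ which is smooth or has a Du Val singularity. Its minimal generators lift to a $G$-stable $K$-space generating $R_{K}:=K\otimes_{\CC[p]}R$. As $R$ is free over $\CC[p]$, Lemma~\ref{lattice.lem}(a) applies to the intersection of $R$ with any finite dimensional $G$-stable $K$-space. We also note that a $\CC[p]$-subalgebra $R'\subset R$ with $R'_{K}=R_{K}$ equals $R$ if all maps $R'/(p-c)\to R/(p-c)$ are injective.

(a) Let $Y$ be smooth. We can choose generators $x,y$ of $R_{K}$ which span a representation $W$ and such that $1,x,y$ is a basis of $R\cap(K+Kx+Ky)$. Then $1,x,y$ are linearly independent on each $X_{c}$. So the stabilizer of $p$ in $G$ acts faithfully on the image of $(x,y)\colon X_{c}\to\AA^{2}$. By Lemma~\ref{groups.lem}(a), applied to $W\oplus\CC p$, this stabilizer is not cyclic. By Lemma~\ref{curve.lem} the image is dense. Hence $R=\CC[p,x,y]$.

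(b) In case (iii) of Lemma~\ref{duval.lem} the function $p$ has degree two on $L$. Let $z$ be the equation of $X^{\rho}$; it restricts to a coordinate on $L$. Being semi-invariant, $p$ has the same $\rho$-character as $z^{2}$. So $z^{2}$ divides $p$, a contradiction.

(c) In case (i) the three generators have the same degree. We choose them as a $\CC[p]$-basis of the intersection of their $K$-span with $R$, spanning a representation of $G$ and diagonalizing $E$. Their relation is
$$
a_{1}x^{2}+a_{2}y^{2}+a_{3}t^{2}=e
$$
with $a_{i},e\in\CC[p]$ having no common factor. None of $x,y,t$ vanishes on $X_{c}$. So $E$ acts faithfully on the image of $X_{c}$ in $\AA^{3}$, which is therefore a surface. It is $E$-stable and not a coordinate plane, so it is not a plane. Hence the relation remains irreducible for $p=c$, and $R=\CC[p,x,y,t]$.

Now $X^{E}$ is a reduced point, so $e$ has degree one. The curve $a_{1}x^{2}=e$ is the fixed locus of an involution, hence a line. It is irreducible, so $a_{1}$ is coprime to $e$. Thus $a_{1}$ is a unit on it and is constant. The same holds for $a_{2},a_{3}$, and so $R=\CC[x,y,t]$.

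(d) In case (ii) put $E:=\langle\rho_{1},\rho_{2}\rangle$ and normalize $x,y$ as in (c). After an affine substitution over $K$, the elements $1,t$ form a basis of $R\cap(K+Kt)$. Then $t$ is non-constant on each $X_{c}$, and $\CC[p,t]=R\cap K[t]$ is $G$-stable. The relation is
$$
a_{1}x^{2}+a_{2}y^{2}=P(p,t),\qquad \deg_{t}P\geq2,
$$
where $a_{1},a_{2}\in\CC[p]$ and $P$ have no common factor. As $t$ is non-constant on the fibers, $a_{1}$ and $a_{2}$ are coprime. Again the image of $X_{c}$ is a surface. Its equation is $E$-semi-invariant, and it is neither $x$, nor $y$, nor a polynomial in $t$. So it is even in $x$ and $y$ and equals the relation for $p=c$. Hence $R=\CC[p,t,x,y]$, and $L$ is the plane curve $P=0$.

The leading coefficient in $p$ of $a_{1}x^{2}+a_{2}y^{2}$ is a semi-invariant quadratic form, hence non-degenerate. So $\deg a_{1}=\deg a_{2}$. Projecting $X$ to the $(p,t)$-plane we compute its Euler characteristic:
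$$
1=\chi(X)=1+2\sum_{a_{1}a_{2}(c)=0}\bigl(1-\#(L\cap X_{c})\bigr).
$$
The polynomial $p|_{L}$ has degree $\geq2$, so at most one of its fibers is a single point. Thus $a_{1}a_{2}$ has at most one zero, and $a_{1},a_{2}$ are constant. By the theorem of \name{Abhyankar-Moh-Suzuki} \cite{AM75} we have $\CC[p,t]=\CC[P,z]$ for some $z$. Since $P$ is semi-invariant, averaging makes $z$ semi-invariant. Then $R=\CC[x,y,z]$.
\end{proof}

\bigskip
\section{Cones and the proof of Theorem~\ref{main.thm}}\label{cones.sec}
We are now in case (C). The threefold $Y$ carries a faithful $\Cst$-action commuting with $G$, with $(Y\setminus0)/\Cst=B$. We call the orbit closures of dimension one {\it rays}. Away from $0$ the singular locus consists of finitely many rays $Y_{i}$, along which $Y$ has a Du Val singularity $\CC^{2}/\Gamma_{i}$. We call $Y_{i}$ {\it split\/} if $\Gamma_{i}$ is cyclic and the isotropy group of the ray in $\Cst$ acts trivially on $\Gamma_{i}=H_{1}(S^{3}/\Gamma_{i})$.

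Put $\Delta:=\sum(1-1/m_{j})C_{j}$, where the $C_{j}\subset B$ are the curves over which the generic isotropy group $\mu_{m_{j}}$ is non-trivial. Then $(B,\Delta)$ is a klt log Fano pair. In particular $B$ is rational with quotient singularities.

\subsection{The link}
Let $M:=(Y\setminus0)/{\mathbb R}_{>0}$ be the link, and let $M^{0}$ be the complement of tubes around its singular circles. By homogeneity, $X$ is the Milnor fiber of the smoothing $s\colon\Spec\RRR\to\CC$ of $Y$. So the boundary $\Sigma$ of the compact Milnor fiber is a homology $5$-sphere. The fibration theorems of \name{Ehresmann} and \name{Milnor} give
$$
\Sigma=M^{0}\cup\bigcup N_{i},
$$
where $N_{i}$ is a bundle over a circle whose fiber is the Milnor fiber of $\CC^{2}/\Gamma_{i}$. This fiber is simply connected. The boundary $\partial N_{i}$ is the boundary of the $i$th tube, a bundle with fiber $S^{3}/\Gamma_{i}$. Let $\bar\Gamma_{i}$ be the group of coinvariants of its monodromy on $H_{1}(S^{3}/\Gamma_{i})$.

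Let $N$ be the union of the $N_{i}$ for $i$ in some set $I$, and let $M_{I}$ be the closure of $\Sigma\setminus N$. By Mayer-Vietoris, $H_{k}(\partial N)\simeq H_{k}(M_{I})\oplus H_{k}(N)$ for $k=1,2$. Here $H_{2}(\partial N)$ is finite, whereas $H_{2}(M_{I})\simeq H^{2}(N)$ is torsion free. Therefore
\begin{equation}\label{homology.eq}
H_{1}(M_{I})=\bigoplus_{i\in I}\bar\Gamma_{i},\qquad H_{2}(M_{I})=0.
\end{equation}
In particular $H^{2}(M,\QQ)=H^{2}(M^{0},\QQ)=0$. So $b_{2}(B)=1$ and $\Cl(Y)$ is finite. By Kummer theory $\Cl(Y)$ is the character group of $H_{1}(M^{0})=\bigoplus_{i}\bar\Gamma_{i}$.

\begin{lem}\label{rays.lem}
Every singular ray is $G$-stable, and at most one has type $A_{1}$.
\end{lem}
\begin{proof}
(a) {\it At most one singular ray is not split.} The leading part of a partial derivative of $R$ defines a $\CC^{+}$-action on $Y$ normalized by $\Cst$. Let $Y_{0}$ be the zero set of its homogeneous invariants of positive degree. A general $\CC^{+}$-orbit $O$ misses $Y_{0}$, and the closure of $\Cst O$ is a divisor. Since $\Cl(Y)$ is finite, this divisor is the zero set of a homogeneous invariant, and so it contains $Y_{0}$. Its image in $B$ is the image of $O\simeq\AA^{1}$ together with at most one point. Hence $Y_{0}$ contains at most one ray.

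Let $h$ be a homogeneous invariant of positive degree which is non-zero on $Y_{i}$. The normal affine surface $\{h=1\}$ is transversal to $Y_{i}$. It has an $\AA^{1}$-fibration which is preserved by the isotropy group of $Y_{i}$. On such a surface the singularities are cyclic quotients, and the reduced fibers are disjoint unions of affine lines \cite[Chap.~3, Lemma~1.4.4]{Miy01}. So our singularity is resolved by a chain of $(-2)$-curves, which is attached to the rest of the completed fiber by a single curve. That curve meets an end of the chain. Otherwise, in contracting the fiber to a component at infinity, we would find a chain $(-2,-1,-2)$ as a proper part of a fiber. Thus the isotropy group does not reverse the chain, and $Y_{i}$ is split.

(b) {\it There are no two split rays with $\Gamma_{1}\simeq\Gamma_{2}$.} Otherwise take $I=\{1,2\}$. By \eqref{homology.eq} the homomorphism $\Gamma_{1}*\Gamma_{2}\to\pi_{1}(M_{I})$ is bijective on $H_{1}$ and surjective on $H_{2}$. By \name{Stallings}' theorem \cite{Sta65} it is then bijective modulo each term of the lower central series. Let $\ell$ be a prime dividing $|\Gamma_{1}|$ and $\zeta$ a primitive $\ell$th root of unity. The free product maps onto the $\ell$-groups $\ZZ[\zeta]/(1-\zeta)^{n}\rtimes\mu_{\ell}$ for all $n$. So $\pi_{1}(M_{I})$ is infinite.

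On the other hand $\pi_{1}(M_{I})$ is a quotient of $\pi_{1}(M^{0})$, because $\pi_{1}(\partial N_{i})$ maps onto $\pi_{1}(N_{i})$. And $\pi_{1}(M^{0})$ is the fundamental group of the smooth locus of a klt singularity, which is finite by \name{Braun}'s theorem \cite{Bra21}. This is a contradiction.

The lemma follows from (a) and (b), since rays of type $A_{1}$ are split.
\end{proof}

\subsection{Reflections}
We need the following fact. {\it If a normal Gorenstein surface singularity has a smoothing with $\QQ$-acyclic Milnor fiber, then it is smooth.} Indeed, the Milnor number is at least $2p_{g}$ \cite{Ste83}. So the singularity is rational and Gorenstein with Milnor number zero.

If $\rho$ is a reflection and $z$ is the equation of $X^{\rho}$, then $\rho f-f\in zR$ for all $f\in R$. Hence the fixed scheme $Y^{\rho}$ is defined by the leading form of $z$. It is Gorenstein, its canonical module is generated in degree $a-\deg z$, and $X^{\rho}$ is a smoothing of it.

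\begin{lem}\label{reflections.lem}
Cases (ii) and (iii) of Lemma~\ref{duval.lem} do not occur at a singular ray.
\end{lem}
\begin{proof}
Assume that one of them occurs. Then $[G,G]\subset\SL_{2}$ contains no four-group, so no ray is in case (i). Every singular ray therefore lies over the point at infinity of $L$, and there is only one.

In case (iii) this ray is not contained in the Cartier divisor $Y^{\rho}$. Otherwise the central element $\rho$ would fix $K$, $x$ and $y$ and multiply $t$ by a primitive cube root of unity, and $F$ would not be semi-invariant. So $Y^{\rho}$ is smooth outside $0$, hence normal. As $X^{\rho}$ is $\QQ$-acyclic, $Y^{\rho}$ is smooth. Thus $a-\deg z>0$. Since $z$ is $G$-semi-invariant, this contradicts (C).

In case (ii) let $z_{i}$ be the equation of $X^{\rho_{i}}$. At a $G$-fixed point of $L$, the $G$-module spanned by $z_{1}$ maps onto the conormal space of $L$, which is irreducible. So this module contains a non-zero anti-invariant of $\rho_{2}$, i.e. a multiple of $z_{2}$. By symmetry we get $\deg z_{1}=\deg z_{2}$.

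The surface $S:=X^{\rho_{1}}/\rho_{2}$ is smooth and $\QQ$-acyclic, and it is a smoothing of $S_{0}:=Y^{\rho_{1}}/\rho_{2}$. The double cover $Y^{\rho_{1}}\to S_{0}$ is free with basis $1$ and the leading form of $z_{2}$. So $S_{0}$ is Gorenstein, with canonical generator in degree $a-\deg z_{1}+\deg z_{2}=a$. It is smooth outside $0$: at smooth points of $Y$ we divide a smooth surface by a reflection, and along the singular ray we use that $F$ contains $y^{2}$. Hence $S_{0}$ is smooth.

So $\OOO(S)$ is generated by two functions whose degrees add up to $a$. They lift to elements of $R$ of degree $<a$, and one of them is non-constant on $L\subset S$. As $G$ acts on $\OOO(L)$ through a cyclic group, there is a non-constant semi-invariant of degree $<a$. This again contradicts (C).
\end{proof}

\subsection{The cone}
By Lemmas~\ref{rays.lem} and~\ref{reflections.lem} there is at most one singular ray, and it is in case (i).

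\begin{lem}\label{plane.lem}
$B\simeq\PP(1,1,n)$ for some $n\geq1$. The curves $C_{j}$ are smooth and rational and lie in the smooth locus of $B$, and the $m_{j}$ are pairwise coprime.
\end{lem}
\begin{proof}
If there is no singular ray, then $M=\Sigma$ is a homology sphere, and we put $G':=G$. Otherwise $H_{2}(N_{1})\simeq H_{2}(\partial N_{1})=\ZZ/2$. Collapsing the fibers of $N_{1}$ shows that $H_{3}(M)=\ZZ/2$ and that the other homology groups are those of a sphere. In this case let $G'$ be generated by the squares in $G$. It is not commutative, because its index is a power of $2$ and $G$ has an irreducible representation of dimension three.

Let $P\subset\Cst$ be non-trivial of prime power order. By \name{Smith}'s inequality the total Betti number of $M^{P}$ is at most $2$ in the first case and at most $4$ in the second. Each component contributes at least $2$, so all components are $G'$-stable. Every singular point of $B$ lies under the singular ray or under a circle which is a component of some $M^{P}$. Hence it is fixed by $G'$.

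The conormal space of a $G'$-stable ray in the smooth locus of $Y$ is irreducible, because $G'$ is not commutative. For the singular ray the same holds with $G$, by (i). So in both cases the isotropy group in $\Cst$ acts on it by scalars. Therefore each singular point of $B$ is resolved by a single curve and does not lie on $\Delta$. Each $C_{j}$ is then smooth and lies under a component of some $M^{P}$. If it has genus $g$, this component contributes at least $2+4g$, so $g=0$. Any two of the $C_{j}$ meet, since $b_{2}(B)=1$. As fixed loci in a manifold are smooth, the $m_{j}$ are pairwise coprime.

It follows that $G'$ acts trivially on the Picard group of the minimal resolution $\tilde B$. If $\tilde B$ is neither $\PP^{2}$ nor a Hirzebruch surface, it contains two negative curves meeting transversally in one point. Both are $G'$-stable. The valuation of rank two given by one of the curves and the point filters each homogeneous component of $\gr R$ by $G'$-stable subspaces with quotients of dimension one. Then $G'$ is commutative, a contradiction.
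\end{proof}

\begin{prop}\label{C.prop}
In case (C) the action is linearizable.
\end{prop}
\begin{proof}
Let $x,y,z$ be the coordinates of $\PP(1,1,n)$ and let $F_{j}$ be the equation of $C_{j}$. The ring
$$
\mathcal C:=\CC[x,y,z,w_{1},\dots,w_{k}]/(w_{j}^{m_{j}}-F_{j})
$$
is graded by the group of classes of $\QQ$-divisors on $B$ generated by the integral divisors and the $C_{j}/m_{j}$. By \name{Demazure}'s construction, $\OOO(Y)$ is the part of $\mathcal C$ whose degrees lie in the kernel of the pull-back to $\Cl(Y)$ (see \cite{Wat81}).

(a) Assume that there is no singular ray. Then $\Cl(Y)=0$, and $Y=\Spec\mathcal C$ is a complete intersection with at most an isolated singularity. Its Milnor fiber $X$ is acyclic, so $Y$ is smooth \cite{Loo84}. Thus $\gr R$ is a polynomial ring. A $G$-stable space of homogeneous generators lifts to $R$, and the action is linearizable.

(b) Assume that there is a singular ray. It lies over the vertex of $B$, the number $n$ is even, and $\Cl(Y)=\ZZ/2$ is detected along the ray. So $\OOO(Y)$ is the part of $\mathcal C$ which is even in $(x,y)$. By Lemma~\ref{plane.lem} each $F_{j}$ is $z$ plus a form in $x,y$. Hence $\OOO(Y)$ is generated by a basis $u=(u_{1},u_{2},u_{3})$ of the quadratic forms in $x,y$ and by $w_{1},\dots,w_{k}$, with relations
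$$
Q_{1}(u)=0,\qquad w_{j}^{m_{j}}-w_{1}^{m_{1}}=Q_{j}(u)\quad(2\leq j\leq k),
$$
where $Q_{1}$ is quadratic. If $\Delta=0$ we take $k=1$ and $w_{1}=z$. The $w_{j}$ can be taken semi-invariant. The span of the $u_{i}$ is $G$-stable and contains no non-zero invariant of the four-group $E\subset[G,G]$.

Lift the generators equivariantly to $R$, and then lift the relations. The fixed scheme $X^{E}$ is a reduced point, and it is defined by $u=0$. For $u=0$ the last $k-1$ relations define a filtered ring whose graded ring is $\CC[\tau^{m/m_{1}},\dots,\tau^{m/m_{k}}]$, where $m:=\prod m_{j}$. In it the first relation generates an ideal of colength one. So its leading form has degree one in $\tau$, which forces $k=1$. Then $Y$ is the product of a quadratic cone and a line, and $a=\deg u_{1}+\deg w_{1}>\deg w_{1}$. This contradicts (C).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.thm}(a)]
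For infinite $G$ this is \cite[Theorem~1]{KR14}. For finite $G$ it follows from Propositions~\ref{cases.prop}--\ref{C.prop}.
\end{proof}

\bigskip
\section{Actions normalizing a variable}

\begin{proof}[Proof of Theorem~\ref{variable.thm}]
By Lemma~\ref{poly.lem} the actions of section~\ref{examples.sec} normalize a variable. In view of Theorem~\ref{main.thm} and \cite[Theorem~1]{KR14}, it remains to linearize a finite commutative group $G$ which acts on a variable $z$ by a character $\chi$. Put $K:=\CC(z)$.

By the theorem of \name{Jung} and \name{van der Kulk}, the spaces $K+Kf$ and $K+Kf+Kg$, where $K[f,g]=K\otimes_{\CC[z]}R$, are the vertices of a tree. So $G$ stabilizes one of them. If it stabilizes $K+Kf$, it also stabilizes $K[f]_{\leq N}$ and $K[f]_{\leq N}+Kg$ for large $N$. In both cases, averaging and Lemma~\ref{lattice.lem} give semi-invariants $f,g\in R$ which generate $K\otimes_{\CC[z]}R$. Choose them so that their Jacobian $J\in\CC[z]$ has minimal degree. If $J$ is constant, then $f,g$ are algebraically independent on each fiber of $z$, and $R=\CC[z,f,g]$.

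Suppose that $J(c)=0$, and let $G_{c}$ be the stabilizer of the fiber $z=c$. On this fiber $f,g$ are algebraically dependent. By \name{Sathaye}'s theorem they then satisfy an equation $F(f,g)=0$ in which $F$ is a variable of the plane (\cite[Remark~2.1]{Sat83}; see the proof of \cite[Lemma~3]{KR14}). We can take $F$ to be $G_{c}$-semi-invariant.

If $F$ involves both $f$ and $g$, the outer edge of its Newton triangle is, up to a scalar and to exchanging $f$ and $g$, a power of $g-bf^{r}$ with $b\neq0$. Hence $g$ and $f^{r}$ have the same $G_{c}$-character. If $c=0$, then $G_{c}=G$, and we replace $g$ by $g-bf^{r}$. If $c\neq0$, then $G_{c}=\ker\chi$, and we replace $g$ by $g-b(z/c)^{k}f^{r}$, where $k$ is chosen to make this semi-invariant. This preserves $J$ and shrinks the triangle.

After finitely many steps $F=g-b$, say, and the same substitution with $r=0$ makes $g$ divisible by $z-c$. Being semi-invariant, $g$ is then divisible by the equation of the $G$-orbit of $c$. Dividing lowers the degree of $J$, a contradiction.
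\end{proof}

\end{document}
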